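\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{pro}[theo]{Proposition}
\def\Proof{\noindent{\bf Proof. }}
\def\comp{{\sf Comp}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\begin{center}
{\LARGE\sf Random points in convex position:\\ a closed formula and sharp asymptotics}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a non-recursive formula for the law of the number of vertices of the convex hull of $n$ uniform points in a disk, and more generally in any planar convex body. We deduce that $n$ uniform points in a disk are in convex position with probability equivalent to $\sqrt3\,(2\pi^2e^2/n^2)^n\exp(-\xi_0(8\pi^4n)^{1/5})$, where $\xi_0=2.3841\ldots$ is the first pole of the tritronqu\'ee solution of Painlev\'e I. This proves and sharpens a prediction of Hilhorst, Calka and Schehr. The equivalent extends to all smooth convex bodies with positive affine curvature.
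\end{abstract}

\section{Introduction}

A convex body is a compact convex subset of the plane with non-empty interior. The area of a set $A$ is $|A|$, and $D$ is the unit disk. We write $P_K^{n,m}$ for the probability that the convex hull of $n$ independent uniform points in the convex body $K$ has exactly $m$ vertices. Thus $P_K^n:=P_K^{n,n}$ is the probability that the points are in convex position. The set of $r$-tuples of positive integers with sum $n$ is $\comp(n,r)$. The letters $c,C$ denote positive constants which may change from line to line.

Marckert \cite{M} computed $P_D^{n,m}$ through a quadratic recursion, each step of which requires a singular double integral. Our aim is to replace this recursion by a closed formula, valid for every $K$, and to derive an asymptotic equivalent from it. The statement needs three definitions.

First, for an indeterminate $q$ and $k\geq1$, set
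\[
a_k=2q\prod_{j=1}^{k-1}\Big(1-\frac{2q}{j(j+1)}\Big),\qquad
s_k(\theta)=\frac{\sin^{k-1}\theta}{(k-1)!},\qquad
\hat s_k(\lambda)=\prod_{j=0}^{k-1}\frac1{\lambda+i(k-1-2j)},
\]
and define the rational function
\begin{equation}\label{hn}
h_n(\lambda,q)=\frac12\sum_{r=1}^n\ \sum_{k\in\comp(n,r)}
\frac{a_{k_1}\hat s_{k_1}(\lambda)\cdots a_{k_r}\hat s_{k_r}(\lambda)}{(k_1+k_2)(k_2+k_3)\cdots(k_{r-1}+k_r)}.
\end{equation}

Second, the Painlev\'e I equation $Y''=6Y^2+\xi$ has a unique solution, the \emph{tritronqu\'ee}, such that
\begin{equation}\label{tri}
Y_1(\xi):=Y(\xi)+\sqrt{-\xi/6}=O(|\xi|^{-2})
\end{equation}
as $\xi\to\infty$ in closed subsectors of $|\arg(-\xi)|<4\pi/5$; see \cite{JK}. It is meromorphic in $\mathbb C$, and $Y(\xi)=(\xi-p)^{-2}+O(1)$ at each pole $p$. It has a smallest real pole $\xi_0=2.3841\ldots$; see \cite{JK}, and \cite{AT} for a rigorous enclosure.

Third, a $C^\infty$ closed convex curve with positive curvature has a parametrisation $\gamma(\sigma)$ with $\det(\gamma',\gamma'')=1$. Its period $L$ is the \emph{affine perimeter}, and the \emph{affine curvature} $\mu(\sigma)$ is defined by $\gamma'''=-\mu\gamma'$. The unit circle has $L=2\pi$ and $\mu=1$.

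\begin{theo}\label{main}
\begin{itemize}
\item[$(i)$] Let $K$ be a convex body with $0$ in its interior, and let $\rho(\theta)$ be its radial function. For every $n\geq1$,
\[
\sum_mP_K^{n,m}q^m=\frac{n!}{(2|K|)^n}\sum_{r=1}^n\sum_{k\in\comp(n,r)}\ \int\limits_{0\le\theta_1<\dots<\theta_r<2\pi}\ \prod_{j=1}^r
\frac{a_{k_j}\,\rho(\theta_j)^{k_{j-1}+k_j}\,s_{k_j}(\theta_{j+1}-\theta_j)}{k_{j-1}+k_j}\,d\theta,
\]
where $k_0=k_r$ and $\theta_{r+1}=\theta_1+2\pi$.
\item[$(i')$] For every $n\geq1$,
\[
\sum_mP_D^{n,m}q^m=\frac{(n-1)!}{(2\pi)^{n-1}}\sum_{|j|<n}\Res_{\lambda=ij}\ e^{2\pi\lambda}h_n(\lambda,q).
\]
\item[$(ii)$] As $n\to\infty$,
\[
P_D^n=\sqrt3\,\Big(\frac{2\pi^2e^2}{n^2}\Big)^n\exp\big(-\xi_0(8\pi^4n)^{1/5}\big)\,\big(1+O(n^{-1/5})\big).
\]
\item[$(iii)$] If $\partial K$ is $C^\infty$, with positive curvature and positive affine curvature, then
\[
P_K^n\sim\sqrt3\,\Big(\frac{e^2L^3}{4|K|\,n^2}\Big)^n\exp\Big(-\xi_0\Big(\frac n{2L}\Big)^{1/5}\int_0^L\mu(\sigma)^{2/5}d\sigma\Big).
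\]
\end{itemize}
\end{theo}

Closed formulas for $P_K^n$ were known for parallelograms and triangles (Valtr \cite{V1,V2}). For general $K$, Marckert and Rahmani \cite{MR} express $P_K^n$ through integrals of recursively defined functions. Buchta \cite{Bu} treated the bi-pointed triangle. If $n$ uniform points are taken in a triangle $0ab$, the probability that exactly $m$ of them are vertices of the convex hull of these points and of $a,b$ is
\begin{equation}\label{buchta}
\sum_{k\in\comp(n,m)}\ \prod_{j=1}^m\frac{2k_j}{(k_1+\dots+k_j)(1+k_1+\dots+k_j)}.
\end{equation}
This is the only outside input in the proof of $(i)$.

On the asymptotic side, B\'ar\'any \cite{Ba} found the limit of $n^2(P_K^n)^{1/n}$ for every $K$, and Morin \cite{Mo1,Mo2} obtained equivalents for polygons. To our knowledge, B\'ar\'any's estimate, which has an error $e^{o(n)}$, was the best rigorous one for the disk. Hilhorst, Calka and Schehr \cite{HCS} predicted, by a non-rigorous expansion, that
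\[
\log P_D^n=-2n\log n+n\log(2\pi^2e^2)-2\epsilon_0(3\pi^4n)^{1/5}+\cdots.
\]
Here $\epsilon_0$ is the principal eigenvalue, whose existence they assume, of integrated Brownian motion killed at $0$ and at a rate equal to its position. Section \ref{sec:iii} constructs this eigenvalue and shows that
\[
\epsilon_0=12^{-1/5}\xi_0=1.450\ldots
\]
So $(ii)$ proves their prediction, identifies its constant, and determines the remaining terms up to $o(1)$.

Some hypothesis on $K$ is needed in $(iii)$, since Valtr's formulas have a power of $n$ as prefactor. We do not treat the asymptotics for bodies whose limit shape, in the sense of \cite{Ba}, contains arcs of parabolas.

\paragraph{Additional references}
Irlbeck and Kabluchko \cite{IK} proved that $P_K^n\le P_D^n$ for all $K$ and $n$, so $(ii)$ is also the equivalent of $\max_KP_K^n$. The generating function of \eqref{buchta}, which we recompute in Proposition \ref{triangle}, was found in hypergeometric form by Besau and Th\"ale \cite{BT}. The proof of Proposition \ref{rec} follows the discrete Riemann--Hilbert method (see Borodin \cite{Bo}). It leads to a solution of the degenerate Painlev\'e III equation which Kitaev \cite{Ki} studied for its own sake. In $(iii)$, the link with integrated Brownian motion is the idea of \cite{HCS}, the use of independent random edges goes back to Sinai \cite{Si}, and the last step is in the spirit of \cite{DM}.

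\section{Proof of Theorem \ref{main}}

Auxiliary notation is local to each subsection.

\subsection{Proof of $(i)$}

We work with formal power series in $t$ and ignore null sets of configurations. Put
\[
[a,b]=\tfrac12\det(a,b),\qquad c_k=\frac{a_{k+1}}{2q},\qquad \Theta(T)=\sum_{k\ge0}c_k\frac{T^k}{k!}.
\]
Suppose that $T=[a,b]>0$. A \emph{path} is a sequence $a=z_0,z_1,\dots,z_r,z_{r+1}=b$, with $r\ge0$, of points of the triangle $0ab$ with increasing arguments. Its \emph{fan area} is $F=\sum_j[z_j,z_{j+1}]$. An inner point $z_j$ is \emph{hidden} if it lies in the triangle $0z_{j-1}z_{j+1}$. A path is a \emph{chain} if all its inner points are hidden, which amounts to saying that its points are in convex position. Integrals over paths or chains include the sum over $r$.

\begin{pro}\label{triangle}
We have
\begin{align}
\int_{\rm chains}(qt)^re^{-tF}&=\Theta(-tT),\label{chain}\\
\int_{\rm paths}(qt)^r\prod_{j=0}^r\Theta(t[z_j,z_{j+1}])&=e^{tT}.\label{path}
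\end{align}
\end{pro}

\Proof Let $f_n$ be the sum over $m$ of $q^m$ times \eqref{buchta}, with $f_0=1$. The convex hull of a chain has area $T-F$, so the left side of \eqref{chain} is $e^{-tT}\sum f_n(tT)^n/n!$. We must therefore show that $f_n=\sum_k\binom nk(-1)^kc_k$. With $f(u)=\sum f_nu^n$ and $g(v)=\sum c_kv^k$, this reads
\begin{equation}\label{fg}
f(u)=(1-u)^{-1}g(v),\qquad v=u/(u-1).
\end{equation}
Removing the last part of the composition in \eqref{buchta} gives $n(n+1)f_n=2q\sum_{j<n}(n-j)f_j$. Equivalently $(uf)''=2qf/(1-u)^2$, and together with $f(0)=1$ this determines $f$.

The definition of $c_k$ shows that $G(v)=v(1-v)g(v)$ satisfies $G''=-2qg$. The right side of \eqref{fg}, multiplied by $u$, is $-(1-u)G(v)$. Its second derivative in $u$ is $-(1-u)^{-3}G''(v)=2q(1-u)^{-3}g(v)$. This proves \eqref{fg}, hence \eqref{chain}.

Now use \eqref{chain}, with $-t$ in place of $t$, to expand each factor in \eqref{path}. This inserts a chain between any two consecutive points. A given path with $r$ inner points is produced once for each subset $S$ of its hidden points, $S$ being the set of inserted points. Its total weight is $(qt)^re^{tF}\sum_S(-1)^{\#S}$. If $r\ge1$, the inner point farthest from the line $ab$ is hidden, and the sum vanishes. Only $r=0$ remains. $\Box$

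\medskip
Give to each non-empty finite set $S=\{z_1,\dots,z_r\}\subset K$, listed by increasing argument and with $z_{r+1}=z_1$, the weight
\begin{equation}\label{weight}
(qt)^r\prod_{j=1}^r\Theta(t[z_j,z_{j+1}]).
\end{equation}
We compute the integral of this weight over all $S$ in two ways.

Let $V$ be the set of points of $S$ which are vertices of $\conv(S\cup\{0\})$. Given $V$, the other points form arbitrary paths in the triangles $0ab$, where $a,b$ are consecutive in $V$ and $[a,b]>0$. By \eqref{path}, integrating them out leaves a factor $e^{t[a,b]}$ for each such triangle. If $0\in\conv V$, or if $V$ is a single point, the resulting weight is $(qt)^{\#V}e^{t|\conv V|}$.

Otherwise exactly one consecutive pair $(b,a)$ has $[b,a]<0$, and it still carries the factor $\Theta(-t[a,b])$. By \eqref{chain}, this factor adds a chain in $0ab$ and subtracts its fan area. Together with $V$, the chain forms the vertex set $V'$ of a convex polygon which avoids $0$ and whose tangents from $0$ touch it at $a$ and $b$. Each such polygon in $K$ is obtained once, with weight $(qt)^{\#V'}e^{t|\conv V'|}$.

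The integral of \eqref{weight} is therefore
\[
\sum_{m\ge1}\frac{(qt)^m}{m!}\int_{K^m}{\bf 1}_{\rm convex\ position}\ e^{t|\conv(z_1,\dots,z_m)|}\,dz
=\sum_{n\ge1}\frac{(t|K|)^n}{n!}\sum_mP_K^{n,m}q^m.
\]

On the other hand, write $z_j=u_je^{i\theta_j}$, so that $[z_j,z_{j+1}]=\frac12u_ju_{j+1}\sin(\theta_{j+1}-\theta_j)$. Take the term of degree $k_j-1$ in the $j$th factor of \eqref{weight}. The radial integrals are $\int_0^{\rho(\theta_j)}u^{k_{j-1}+k_j-1}du$. Comparing the coefficients of $t^n$ gives $(i)$. $\Box$

\subsection{Proof of $(i')$}

For the disk, the integrand in $(i)$, summed over $k$, is a cyclically symmetric function of the gaps $\theta_{j+1}-\theta_j$. Given the gaps, $\theta_1$ ranges over an interval whose length is the last gap, and by symmetry we may replace this length by $2\pi/r$. Hence
\[
\sum_mP_D^{n,m}q^m=\frac{(n-1)!}{(2\pi)^{n-1}}\sum_r\frac nr\sum_{k\in\comp(n,r)}\ \prod_{j=1}^r\frac{a_{k_j}}{k_{j-1}+k_j}\ (s_{k_1}*\dots*s_{k_r})(2\pi),
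\]
where $*$ is convolution on $[0,\infty)$. Since $2n=\sum_j(k_{j-1}+k_j)$, every cyclically symmetric $\Phi$ satisfies
\begin{equation}\label{cyc}
\frac nr\sum_{k\in\comp(n,r)}\frac{\Phi(k)}{\prod_{j=1}^r(k_{j-1}+k_j)}=\frac12\sum_{k\in\comp(n,r)}\frac{\Phi(k)}{\prod_{j=2}^{r}(k_{j-1}+k_j)}.
\end{equation}
The Laplace transform of $s_k$ is $\hat s_k$: this is clear for $k\le2$, and $s_{k+1}''+k^2s_{k+1}=s_{k-1}$ for $k\ge2$. The double sum above is thus the inverse Laplace transform of $h_n$ at $2\pi$, which is the announced sum of residues. $\Box$

\subsection{Proof of $(ii)$}

The terms of \eqref{hn} have alternating signs. We first turn the sum into a recursion with positive coefficients. We then analyse this recursion for real $\lambda$, and finally invert the Laplace transform.

\begin{pro}\label{rec}
The coefficient of $q^n$ in $h_n(\lambda,q)$ is $\lambda^{2-3n}b_n(1/\lambda)/n$, where $b_1=1$ and
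\begin{equation}\label{bn}
\big(1+\e^2(n-1)^2\big)\,b_n(\e)=\sum_{j=1}^{n-1}\Big(6-\frac4j\Big)b_j(\e)\,b_{n-j}(\e),\qquad n\ge2.
\end{equation}
For $\e>0$, the series $B(y)=\sum b_n(\e)y^n$ equals $-\e^2(y\partial_y)^2\log\tau$ for an entire function $\tau$.
\end{pro}

\Proof Let $\phi_k=x^k\hat s_k(\lambda)\,[q^k]a_k$, where $[q^k]a_k=2(-2)^{k-1}/(k!\,(k-1)!)$. Then
\begin{equation}\label{phi}
\phi_1=\frac{2x}\lambda,\qquad\phi_2=\frac{-2x^2}{\lambda^2+1},\qquad
\phi_{k+1}=\frac{4x^2\phi_{k-1}}{k^2(k^2-1)(\lambda^2+k^2)}\quad(k\ge2).
\end{equation}
Write $\delta$, or a prime, for $x\partial_x$. Set $h=\sum_nx^n[q^n]h_n$ and $U=h'$. For $\lambda>0$, the matrix $M=(\phi_j/(j+k))_{j,k\ge1}$ is of trace class and entire in $x$. By \eqref{cyc},
\[
h=\delta\sum_{r\ge1}\frac{\tr M^r}r=-\delta\log\tau,\qquad\tau=\det(1-M).
\]

Define a formal series in $x$, with coefficients rational in $\kappa$, by
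\[
\psi(\kappa)=1+\sum_{j\ge1}\frac{\phi_j\psi(j)}{j+\kappa}.
\]
Iterating this equation gives $\sum_j\phi_j\psi(j)=2h$. Consider all such series $f$ whose poles are simple, lie at negative integers, and satisfy $\Res_{-k}f=\phi_kf(k)$ for all $k\geq1$. This class contains $\psi$. It is stable under $\delta+\kappa/2$, and under multiplication by $\kappa^2$ or by a series in $x$. A member which vanishes at $\kappa=\infty$ satisfies $f=\sum_j\phi_jf(j)/(j+\kappa)$, and so is zero by induction on the order in $x$. It follows that
\[
\psi''+\kappa\psi'-2U\psi=0.
\]
Substituting the expansion $\log\psi=\sum_jg_j\kappa^{-j}$ at infinity yields
\[
g_1=2h,\qquad g_2=-2U,\qquad g_3'=2U''-4U^2,\qquad g_4=-2U''+8U^2.
\]

Next consider the even function
\[
\Omega(\kappa)=(\lambda^2+\kappa^2)\,\psi(\kappa-1)\psi(-\kappa-1)-\frac{4x^2}{\kappa^2(\kappa^2-1)}\,\psi(1+\kappa)\psi(1-\kappa).
\]
The three relations in \eqref{phi} cancel, respectively, its double pole at $0$, its poles at $\pm1$, and its poles at $\pm k$ for $k\ge2$. Each coefficient of $\Omega$ is thus a polynomial in $\kappa$, and the term in $\kappa^{-2}$ at infinity vanishes:
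\[
\lambda^2(g_1+g_2)+(g_1+g_2)^2+g_1+3g_2+3g_3+g_4=0.
\]
Applying $\delta/2$ gives $(1-\delta)\big[(\delta-1)^2U+\lambda^2U-6U^2+4hU\big]=0$. With $x=\lambda^3y$, $U=\lambda^2B$ and $\e=1/\lambda$, this is \eqref{bn}. $\Box$

\begin{pro}\label{pole}
Let $y_c=2/27$ and $a=(81\e^4/2)^{1/5}$. There are $\sigma>\xi_0$ and numbers $\xi_\e=\xi_0+O(\e^{2/5})$ such that, as $\e\downarrow0$ and uniformly in $n$,
\[
b_n(\e)\,y_c^n=\e^2n\,e^{-na\xi_\e}+O(e^{-na\sigma}).
\]
\end{pro}

\Proof {\sl A second order equation.} Now $\delta$ and the prime stand for $y\partial_y$. Put $p=B/y$ and $H=\sum b_ny^n/n$. Then \eqref{bn} reads
\[
\e^2p''+p=1+6yp^2-4Hp.
\]
Since $(yp-H)'=yp'$ and $p(0)=1$, we have the first integral $\e^2p'^2=4p^2(yp-H)-(p-1)^2$. Eliminating $H$, we find that $v=-\log p$ solves
\begin{equation}\label{P3}
\e^2v''+f(v,y)=0,\qquad f(v,y)=2ye^{-v}-e^v+e^{2v}.
\end{equation}

The index $0$ will refer to $\e=0$. The function $s=e^{v_0}$ is the root of $s^2(1-s)=2y$ with $s(0)=1$. It is analytic and non-zero off $[y_c,\infty)$. We have $s(y_c)=2/3$, so $\sum b_n(0)y_c^n=1/9$. Put $v_c=\log(2/3)$, $\zeta=y/y_c-1$ and $r=\sqrt{-\zeta/3}$. Then
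\begin{equation}\label{taylor}
f(v_c+u,y)=\tfrac29\zeta+\tfrac23u^2+O(|u|^3+|\zeta u|),
\end{equation}
and near $y_c$ the function $v_0=v_c+r+O(r^2)$ is analytic in $r$. Let
\[
\omega=\partial_vf(v_0,y)=s(3s-2)=1-12B_0+4H_0.
\]
The series $1-\omega$ has positive coefficients and equals $1$ at $y_c$. So $\Re\omega>0$ for $|y|\le y_c$, $y\ne y_c$. Near $y_c$ we have $\omega=\frac43r+O(|\zeta|)$. Hence, for some $\eta>0$,
\[
\Re\omega\ge c|\zeta|^{1/2}\quad\text{on}\quad{\cal R}=\{|y|\le y_c+\eta,\ |\arg(-\zeta)|\le3\pi/4\}.
\]

{\sl A maximum principle.} Let $\beta=\sqrt{2a}$, so that $\e^2=2a^3/(9\beta)$ is of order $a^{5/2}$. Let $M$ be a large constant, and let $\Gamma$ be a circle or a circular arc, centred at $0$ and contained in ${\cal R}\cap\{|\zeta|\ge Ma\}$. Suppose that $v$ and a function $\tilde v$ are both within $\beta$ of $v_0$ on $\Gamma$. Set $\varrho=\e^2\tilde v''+f(\tilde v,y)$ and $\Delta=v-\tilde v$. In terms of the angle $\varphi=\arg y$,
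\[
\e^2\partial_\varphi^2\Delta=(\omega+O(\beta))\Delta+\varrho.
\]
At a maximum of $|\Delta|$ which is not an endpoint of $\Gamma$, we have $\Re(\bar\Delta\,\partial_\varphi^2\Delta)\le0$. For $M$ large, at such a point,
\begin{equation}\label{max}
|\Delta|\le C|\varrho|\,|\zeta|^{-1/2},
\end{equation}
with $C$ independent of $M$. For $\tilde v=v_0$ we have $\varrho=O(a^{5/2}|\zeta|^{-3/2})$, and the right side of \eqref{max} is at most $C\beta/M^2\le\beta/2$. We have proved:
\begin{quote}
$(*)$ If $|v-v_0|\le\beta$ on $\Gamma$, and $|v-v_0|\le\beta/2$ at its endpoints (if any), then $|v-v_0|\le\beta/2$ on $\Gamma$.
\end{quote}
Recall that $e^v=y/B$ is meromorphic and that $v(0)=v_0(0)$. By $(*)$ and continuity in the radius, $v$ is analytic and $|v-v_0|\le\beta/2$ in the disk $|y|\le y_c(1-Ma)$.

{\sl Convergence to $Y$.} On this disk take $\tilde v=v_0+d$, where $d=-\beta Y_1(\zeta/a)$. By \eqref{tri} and Cauchy's estimates, $\partial_\zeta^jd=O(a^{5/2}|\zeta|^{-2-j})$. The Painlev\'e equation says that
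\[
\e^2\partial_\zeta^2(r+d)+\tfrac23(2rd+d^2)=0.
\]
Moreover, since $\delta=(1+\zeta)\partial_\zeta$,
\[
f(\tilde v,y)=\tfrac23(2rd+d^2)+O(|\zeta d|),\qquad\tilde v''=\partial_\zeta^2(r+d)+O(|\zeta|^{-1/2}).
\]
Thus $\varrho=O(a^{5/2}/|\zeta|)$. By \eqref{max}, $v-\tilde v=O(a)$ on the boundary circle, hence in the whole disk.

As a function of $\xi=\zeta/a$, we therefore have $(v_c-v)/\beta=Y(\xi)+O(\beta)$ in a complex neighbourhood of $-M-1$. By \eqref{P3} and \eqref{taylor}, this function solves a regular $O(\beta)$ perturbation of Painlev\'e I. The estimate thus propagates along any fixed path avoiding the poles of $Y$.

From now on write $y=y_ce^{a\xi}$, which changes a bounded $\xi$ by $O(a)$. Locally uniformly off the poles of $Y$, we get
\begin{equation}\label{conv}
v=v_c-\beta Y+O(\beta^2),\qquad-\partial_\xi^2\log\tau=\frac{9B}\beta=\frac1\beta+Y(\xi)+O(\beta).
\end{equation}
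Integrate the second relation against $\xi-p$ and $(\xi-p)^2$ on a small circle around a pole $p$ of $Y$. We find that $\tau$ has exactly one zero inside, which is simple and lies at $p+O(\beta)$. Let $\xi_\e$ be the zero near $\xi_0$. It is real, since $\tau$ is real on $\R$.

{\sl The other poles.} By Pringsheim's theorem, the radius of convergence of $B$ is $y_ce^{a\xi_\e}$. So $Y$ has no pole with $\Re\xi<\xi_0$. Since $b_n\geq0$ and $1-\cos2\varphi\le4(1-\cos\varphi)$, letting $\e\to0$ in \eqref{conv} gives
\[
\Re\big(Y(\xi)-Y(\xi+2it)\big)\le4\,\Re\big(Y(\xi)-Y(\xi+it)\big),\qquad\xi<\xi_0,\ t\in\R.
\]
If $\xi_0+it$ is a pole, the right side stays bounded as $\xi\uparrow\xi_0$, so $\xi_0+2it$ is a pole too. For $t\ne0$, iterating this contradicts \eqref{tri}. By \eqref{tri} again, a vertical strip contains finitely many poles. Hence there is $\sigma>\xi_0$ such that $\xi_0$ is the only pole with $\Re\xi\le\sigma$.

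Finally consider the arcs
\[
\{y_ce^{a(\xi+it)}:\ M'\le t\le2\pi/a-M'\},\qquad-M-1\le\xi\le\sigma.
\]
If $M'$ is a large constant and $\e$ is small, they lie in ${\cal R}\cap\{|\zeta|\ge Ma\}$. By \eqref{tri} and \eqref{conv}, $|v-v_0|\le\beta/2$ at their endpoints. By $(*)$ and continuity in $\xi$, this bound holds on all of them.

Together with \eqref{conv}, this shows that $B=O(1)$ on the circle $|y|=y_ce^{a\sigma}$, and that its only pole inside is $y_\e=y_ce^{a\xi_\e}$. The singular part there is that of $-\e^2\delta^2\log(1-y/y_\e)=\e^2\sum n(y/y_\e)^n$. Cauchy's formula concludes. $\Box$

\medskip
\noindent{\sl Proof of Theorem \ref{main}$(ii)$.} Take $\e=2\pi/(3n)$, so that $na=(8\pi^4n)^{1/5}$. Proposition \ref{pole} gives
\begin{equation}\label{bas}
b_n(\e)=\e^2n\,(27/2)^ne^{-\xi_0(8\pi^4n)^{1/5}}\big(1+O(n^{-1/5})\big).
\end{equation}
By $(i')$ and Proposition \ref{rec}, integrating on the line $\lambda=(1+iu)/\e$, $u\in\R$,
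\begin{equation}\label{inv}
P_D^n=\frac{(n-1)!\,b_n(\e)}{n(2\pi)^{n-1}}\cdot\frac1{2\pi i}\int e^{2\pi\lambda}\lambda^{2-3n}R(u)\,d\lambda,\qquad R(u)=\frac{b_n(1/\lambda)}{b_n(\e)}.
\end{equation}
By \eqref{bn}, $b_n(\e)$ is a combination, with positive constant coefficients, of products of $n-1$ factors $(1+\e^2j^2)^{-1}$ with $j<n$. Choose one term with probability proportional to its value, and call $\chi_1,\dots,\chi_{n-1}\in[0,5]$ its numbers $\e^2j^2$. Then
\[
R(u)=\E\prod_lF(\chi_l,u),\qquad F(\chi,u)=\frac{1+\chi}{1+\chi(1+iu)^{-2}},
\]
and by \eqref{bas},
\[
\E\prod_l(1+\chi_l)=\frac{b_n(0)}{b_n(\e)}\le e^{Cn^{1/5}}.
\]
For small $u$ we have $1+|F-1|\le(1+\chi)^{C|u|}$. Jensen's inequality then gives $|R(u)-1|\le C|u|n^{1/5}$ for $|u|\le n^{-1/5}$. For all $u$,
\[
\frac{|(1+iu)^2+\chi|^2}{(1+\chi)^2}=1+\frac{u^4-2u^2(\chi-1)}{(1+\chi)^2}\ge\max\Big(1-\frac{u^2}4,\frac12\Big)\ge(1+u^2)^{-2/3}.
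\]
So $|F|\le(1+u^2)^{4/3}$, and $|1+iu|^{2-3n}|R(u)|\le(1+u^2)^{-n/6}$. Altogether,
\[
\int|1+iu|^{2-3n}\,|R(u)-1|\,du=O(n^{-4/5}).
\]
With $R$ replaced by $1$, the last factor of \eqref{inv} equals $(2\pi)^{3n-3}/(3n-3)!$, and the corresponding integral $\int e^{3inu}(1+iu)^{2-3n}du$ is of order $n^{-1/2}$. The replacement therefore costs a relative error $O(n^{-3/10})$. Now \eqref{bas} and Stirling's formula give $(ii)$. $\Box$

\subsection{Proof of $(iii)$}\label{sec:iii}

We first estimate
\[
Z(z)=\sum_{m\ge2}\frac{(z|K|)^m}{m!}P_K^m,\qquad z=\Lambda^3/2,\quad\Lambda=\e^{-5}\to\infty.
\]
This is the total mass of the convex polygons in $K$ when each vertex carries $z$ times Lebesgue measure.

Write edge vectors as $\ell\gamma'(\sigma)$, so that Lebesgue measure becomes $\ell\,d\ell\,d\sigma$. Let $(\sigma_j,\ell_j)$ be a Poisson process on $[0,L)\times\R_+$ with intensity $z\ell e^{-\Lambda\ell}d\sigma\,d\ell$. Its total mass is $\Lambda L/2$. Given a point $p$, put
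\[
p(\sigma)=p+\sum_{\sigma_j\le\sigma}\ell_j\gamma'(\sigma_j),\qquad X(\sigma)=\det\big(\gamma'(\sigma),p(\sigma)-\gamma(\sigma)\big).
\]
The pair $(X,X')$ is a system of affine coordinates for $p(\sigma)$, and
\[
X''+\mu X=1-\sum_j\ell_j\delta_{\sigma_j}.
\]
If the edges add up to $0$, they form a convex polygon. It lies in $K$ exactly when $X\ge0$, and it satisfies $\sum\ell_j=L-\int\mu X$. Hence
\[
Z=e^{3\Lambda L/2}\,{\cal T},
\]
where $\cal T$ is the integral over $p$ of the density at $0$ of the sum of the edges, under the Poisson law weighted by $e^{-\Lambda\int\mu X}{\bf 1}_{X\ge0}$.

We shall use the following rough bound. If an event $\cal E$ depends only on the edges in an arc of length $L/2$, its contribution to $\cal T$ is at most
\begin{equation}\label{rough}
z|K|\big(\P({\cal E})+e^{-\Lambda L/4}\big).
\end{equation}
Indeed, the weight is at most $1$ and $p\in K$. If the complementary arc carries edges, they are independent with densities at most $z$, and we integrate one of them last. It carries none with probability $e^{-\Lambda L/4}$, and in that case we forget $\cal E$ and use an edge of the first arc.

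Rescale by $x(t)=\e^{-4}X(\e t)$, and write $w=(x,v)$ with $v=\dot x$. Then
\[
dv=-\e^2\mu(\e t)\,x\,dt+dW^\e,\qquad W^\e(t)=\e^2S(t/\e^4),
\]
where $S$ is a fixed centred compound Poisson process, with variance $3$ per unit time and an exponential moment. The weight becomes $\exp(-\int\mu(\e t)x\,dt){\bf 1}_{x\ge0}$.

The limit process is given by $dv=dW$, with $W$ a Brownian motion of variance $3$. For this process and a constant $\mu>0$, define on $L^2(\R_+\times\R)$
\[
R_\mu^Tf(w)=\E_w\Big[e^{-\mu\int_0^Tx}\,{\bf 1}_{x\ge0\text{ on }[0,T]}\,f(w(T))\Big].
\]
For both processes, $\int_0^T|x|\ge c|w(0)|-C\sup|\text{noise}|$. Hence, for fixed $T$ and uniformly for small $\e$,
\begin{equation}\label{decay}
\text{the expected weight over a time $T$, starting from $w$, is at most }Ce^{-c|w|}.
\end{equation}
The kernel of $R_\mu^T$ is bounded, hence Hilbert--Schmidt by \eqref{decay}. It is positive almost everywhere, since any two states with $x>0$ are joined by a smooth positive path. By Jentzsch's theorem \cite[V.6.6]{Sc}, the spectral radius of such an operator is a simple positive eigenvalue with a positive eigenfunction, and the other eigenvalues are smaller in modulus.

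By the semigroup property, this eigenvalue has the form $e^{-TE(\mu)}$, and the eigenfunction $\psi_\mu$, which is bounded, does not depend on $T$. By time reversal, the adjoint eigenfunction is $\psi_\mu^*(x,v)=\psi_\mu(x,-v)$. Normalise by $\langle\psi_\mu^*,\psi_\mu\rangle=1$, and let $\Pi_\mu$ be the spectral projection. Since $R_\mu^T$ is analytic in $\mu$, so is $\psi_\mu\in L^2$.

Brownian scaling conjugates $R_\mu^T$ to $R_1^{T\mu^{2/5}}$. Thus $E(\mu)=E(1)\mu^{2/5}$, and we can fix $T_0$ such that
\begin{equation}\label{gap}
\|R_\mu^T(1-\Pi_\mu)\|\le\tfrac14e^{-TE(\mu)}
\end{equation}
for all $T\ge T_0$ and all values $\mu$ of the affine curvature.

Cut $[0,L/\e]$ into $J=\lfloor L/(\e T_0)\rfloor$ intervals of equal length $T$. On $[jT,(j+1)T]$, let $Q_j$ be the weighted transition operator of the jump process, restricted to paths with at least one jump. Let $\tilde R_j$ be that of the Gaussian process, with the same varying $\mu(\e t)$. By \eqref{rough},
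\begin{equation}\label{trace}
{\cal T}=\tr(Q_0\cdots Q_{J-1})+O(e^{-c/\e^4}).
\end{equation}
Write $\mu_j=\mu(\e jT)$, $\psi_j=\psi_{\mu_j}$ and $\Pi_j=\Pi_{\mu_j}$.

\begin{pro}\label{approx}
Uniformly in $j$:

$(a)$ $Q_j-R_{\mu_j}^T\to0$ in Hilbert--Schmidt norm;

$(b)$ $(Q_j-\tilde R_j)\psi_{j+1}$ and $(Q_j-\tilde R_j)^*\psi_j^*$ are $O(\e^{3/2})$ in $L^1$ and $O(\e^{3/4})$ in $L^2$.
\end{pro}

\Proof $(a)$ We may assume that $\mu_j$ converges. Over a fixed time, the effect of one jump on the final state is $\e^2$ times a random vector with uniformly bounded density and exponential tails. By the local limit theorem for densities, the unweighted transition densities are uniformly bounded and converge locally uniformly to the Gaussian ones.

Drop the weight during the last $\eta$ units of time. For almost every starting point, the minimum of the limit path has no atom at $0$, so the weighted law at time $T-\eta$ converges weakly by Donsker's theorem. The law at time $T$ then converges in total variation, by the local limit theorem and Scheff\'e's lemma.

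Dropping the weight only increases the kernel, and the added mass tends to $0$ when $\e\to0$ and then $\eta\to0$. So the original kernels converge in $L^1$ for almost every starting point. By \eqref{decay} they converge in $L^1$ of both variables. Being uniformly bounded, they converge in $L^2$.

$(b)$ Let $\psi=\psi_{j+1}$, defined everywhere by its eigenvalue equation and extended by $0$ to $x<0$. For $0<\rho\le1$,
\begin{equation}\label{mono}
\psi(x+\alpha,v+\alpha')\ge\psi(x,v)-C\rho\qquad\text{if }\rho\le\alpha\le3\rho,\ |\alpha'|\le\rho.
\end{equation}
To see this, use the eigenvalue equation at time $1$. Add to the path the non-negative function $(\alpha+\alpha't)\chi(t)$, where $\chi\geq0$ is smooth, equal to $1$ near $0$ and to $0$ near $1$. This preserves positivity and the final state, and multiplies the weight by at least $e^{-C\rho}$. By the Cameron--Martin formula, the law of the shifted path is within $C\rho$, in total variation, of that of the process started at $(x+\alpha,v+\alpha')$. This proves \eqref{mono}.

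The theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, applied at integer times and combined with the exponential tails of the oscillations in between, couples $S$ with a Brownian motion. Their distance on $[0,N]$, $N\geq2$, exceeds $C\log N+u$ with probability at most $Ce^{-cu}$.

Take $\rho=\e^{5/3}$, and start both processes from a point of the box $0\le x\le\log^2\e$, $|v|\le\log^2\e$. Outside an event of probability $O(\rho)$, there is a jump and the two processes stay within $\rho$ of each other in both coordinates. With $F=\tilde R_j\psi$, \eqref{mono} then gives
\[
F(x-2\rho,v)-C\rho\le Q_j\psi(x,v)\le F(x+2\rho,v)+C\rho.
\]
The same bounds hold for $F(x,v)$ itself. Hence
\[
|Q_j\psi-F|\le F(x+2\rho,v)-F(x-2\rho,v)+2C\rho.
\]
Since $F$ is bounded, the integral over the box telescopes to $O(\rho\log^4\e)=O(\e^{3/2})$. The complement of the box is negligible by \eqref{decay}. The $L^2$ bound follows because both functions are bounded.

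Finally, given the noise, the flow preserves area. Reversing time and the sign of $v$ therefore turns $Q_j^*$ and $\tilde R_j^*$ into operators of the same kind, with $\mu$ read backwards. The same proof applies to them. $\Box$

\begin{pro}\label{Z}
As $\Lambda\to\infty$,
\[
\log Z=\tfrac32\Lambda L-E(1)\,\Lambda^{1/5}\int_0^L\mu^{2/5}d\sigma+O(\Lambda^{-1/10}).
\]
\end{pro}

\Proof Let $\alpha_j=\langle\psi_j^*,Q_j\psi_{j+1}\rangle$. On the $j$th interval, $\mu(\e t)$ is affine up to $O(\e^2)$. Expanding the weight gives, in operator norm,
\[
\tilde R_j=R_{\mu_j}^T+(\mu_{j+1}-\mu_j)G_{\mu_j}+O(\e^2),
\]
where $G_\mu$ is $R_\mu^T$ with the extra factor $-\int_0^T(t/T)x\,dt$. This operator is bounded and smooth in $\mu$. By Proposition \ref{approx}$(b)$ and the boundedness of $\psi_j^*$,
\[
\log\alpha_j=-TE(\mu_j)+g(\mu_j)(\mu_{j+1}-\mu_j)+O(\e^{3/2})
\]
for a function $g$ which is Lipschitz uniformly in $T\in[T_0,2T_0]$. Sum over $j$. As $\mu$ is periodic, the middle terms add up to $\oint g(\mu)d\mu+O(\e)=O(\e)$, and the first terms form a trapezoidal sum. So
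\[
\sum_j\log\alpha_j=-\e^{-1}\int_0^LE(\mu(\sigma))\,d\sigma+O(\e^{1/2}).
\]

By Proposition \ref{approx}$(b)$, the blocks $(1-\Pi_j)Q_j\Pi_{j+1}$ and $\Pi_jQ_j(1-\Pi_{j+1})$ have norm $O(\e^{3/4})$. By $(a)$ and \eqref{gap}, the block $(1-\Pi_j)Q_j(1-\Pi_{j+1})$ has norm at most $\alpha_j/2$ and bounded Hilbert--Schmidt norm.

Insert $\Pi_j+(1-\Pi_j)$ before each $Q_j$ in \eqref{trace}, and expand. Choosing $\Pi_j$ everywhere gives $\prod\alpha_j$. Choosing it nowhere gives $O(2^{-J})\prod\alpha_j$. The other terms have $m\ge1$ maximal cyclic runs of factors $1-\Pi_j$. Each run has at most $J$ starting points and costs two off-diagonal blocks, and its length is summed by a geometric series. For given $m$, these terms contribute at most $(CJ\e^{3/2})^m\prod\alpha_j$. Hence ${\cal T}=(1+O(\e^{1/2}))\prod\alpha_j$. $\Box$

\medskip
\noindent{\sl Proof of Theorem \ref{main}$(iii)$.} Take $\Lambda=2n/L$. Normalise the measure on polygons by $Z$, and let $\nu$ be the number of vertices. Since $\E e^{u\nu}=Z(ze^u)/Z(z)$, Proposition \ref{Z} shows that $(\nu-n)/\sqrt n$ converges in law to a centred Gaussian with variance $1/3$. We need the local version of this statement.

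Cut $[0,L)$ into $2n$ cells of length $1/\Lambda$, and condition on the points $p(\sigma)$ at their ends. The parts of the polygon in different cells are then independent. In a cell with at least one edge, this part is a convex chain in $\Delta\cap K$, where $\Delta$ is the triangle formed by its chord and the two extreme directions of the cell. The chains with $m$ inner vertices have mass at most $(z|\Delta\cap K|)^m/m!$, with equality for $m=0,1$.

Call the cell \emph{good} if $c\le z|\Delta\cap K|\le C$. In a good cell, $m=0$ and $m=1$ both have conditional probability bounded below. The characteristic function of $m$ then has modulus at most $e^{-cu^2}$ for $|u|\le\pi$.

Suppose that a cell contains exactly two edges, one in its first third and one in its last third, both with $\Lambda\ell\in[1,2]$. They span a triangle of area at least $c\Lambda^{-3}$ inside $\Delta\cap K$, and $|\Delta|\le C\Lambda^{-3}$. So the cell is good, for suitable constants. Under the Poisson law, these events are independent and have a fixed positive probability. Apply \eqref{rough} to the first $n$ cells, and recall that ${\cal T}\ge e^{-Cn^{1/5}}$. We find that the polygon has at least $cn$ good cells, except with probability $e^{-cn}$.

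Hence $|\E e^{iu\nu}|\le e^{-cnu^2}+e^{-cn}$ for $|u|\le\pi$. Fourier inversion and dominated convergence give $\P(\nu=n)\sim(2\pi n/3)^{-1/2}$. Since $z=4n^3/L^3$,
\[
P_K^n=\frac{n!\,Z\,\P(\nu=n)}{(z|K|)^n}\sim\sqrt3\,\Big(\frac{e^2L^3}{4|K|n^2}\Big)^n\exp\Big(-E(1)\Big(\frac{2n}L\Big)^{1/5}\int_0^L\mu^{2/5}d\sigma\Big).
\]
The constant $E(1)$ does not depend on $K$. Taking $K=D$ and comparing with $(ii)$ gives $E(1)=2^{-2/5}\xi_0$, which proves $(iii)$. $\Box$

\medskip
The eigenvalue $\epsilon_0$ of \cite{HCS} corresponds to a noise of variance $1$ instead of $3$. By scaling, $\epsilon_0=3^{-1/5}E(1)=12^{-1/5}\xi_0$.

\section{Effective computation of $P_D^{n,m}$}

Formula $(i')$ can be evaluated by hand for small $n$. It gives
\begin{align*}
\sum_mP_D^{4,m}q^m&=q^4+\frac{35}{12\pi^2}\,q^3(1-q),\\
\sum_mP_D^{5,m}q^m&=q^5+\frac{20}{3\pi^2}\,q^4(1-q)+\frac{15}{16\pi^2}\,q^3(1-q)\Big(1-\frac q3\Big).
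\end{align*}
We recover the values $P_D^{5,3}=\frac{15}{16\pi^2}$, $P_D^{5,4}=\frac{65}{12\pi^2}$ and $P_D^5=1-\frac{305}{48\pi^2}$ of \cite{M}.

For $P_D^n$ alone, it is faster to use \eqref{bn}. This takes $O(n^2)$ operations on rational functions, followed by one sum of residues. The convergence in $(ii)$ is slow, as its error term suggests: for $n=8$, the exact value in \cite{M} is still about six times the equivalent.

\end{document}
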